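\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\P{\mathbb P}
\def\O{\mathcal O}\def\D{\mathcal D}\def\A{\mathcal A}\def\R{\mathcal R}
\def\m{\mathfrak m}\def\q{\mathfrak q}
\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}
\def\cusp{\mathrm{cusp}}\def\red{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Gal}{Gal}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\title[The residually reducible case]{Deformation rings and Hecke algebras in the residually reducible totally real case}
\author{Claude}
\date{Autonomous unpublished manuscript}
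\begin{document}
\begin{abstract}
We identify nearly ordinary deformation rings with Hecke algebras of Hilbert modular forms, integrally, when the residual representation is reducible. The totally real field and the sizes of the residual Selmer groups are arbitrary. The cuspidal Hecke algebra is in general not a complete intersection. It is cut out by a regular sequence in a variety of complexes, and we compute its Cohen--Macaulay type.
\end{abstract}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Which two dimensional $p$-adic Galois representations of a totally real field $F$ come from Hilbert modular forms? The most precise kind of answer is an isomorphism $R\simeq T$ between a deformation ring and a Hecke algebra, because it also describes all congruences between the forms. Extending the work of Wiles and Taylor--Wiles, Fujiwara \cite[Theorem 0.1]{Fu} proved such an isomorphism over totally real fields, and showed that both rings are complete intersections. His standing assumption is that the residual representation $\bar\rho$ is absolutely irreducible. Here we treat reducible $\bar\rho$, that is, Eisenstein maximal ideals.

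Two kinds of results are known for reducible $\bar\rho$. The first concerns points. Skinner--Wiles \cite{SW2} and Pan \cite{Pa} proved the modularity of irreducible deformations, mainly for $F$ abelian over $\Q$. Dotto--Thorne \cite{DT} have recently obtained further modularity theorems over totally real fields. Modularity of points does not detect nilpotents or $p$-torsion in $R$.

The second kind is integral. It includes theorems of Skinner--Wiles \cite{SW1}, Calegari--Emerton \cite{CE}, Berger--Klosin \cite{BK}, Wake--Wang-Erickson \cite{WW1,WW3}, Hsu--Wake--Wang-Erickson \cite{HWW} and Lang--M\"uller--Palvannan \cite{LMP}. The integral theorems known to us require certain Selmer groups to be small, or concern special levels over $\Q$.

Let $p$ be odd, $\bar\rho=\chi_1\oplus\chi_2$ and $\chi=\chi_1/\chi_2$. Let $\D$ be a nearly ordinary deformation type (Definition \ref{type}), of any level and any discrete infinity type. At each $v|p$ it prescribes which $\chi_i$ the nearly ordinary character lifts. Let $d_i$ be the sum of $[F_v:\Q_p]$ over the places where this is $\chi_i$. We number the characters so that $d_1\geq d_2$.

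Let $R_\D$ be the ring of traces of deformations of type $\D$, and $R_\D^\red$ its quotient classifying sums of two characters. Let $T_\D$ be the Hecke algebra of the holomorphic eigenforms of type $\D$, and $T_\D^\cusp$ its cuspidal quotient.

\begin{thm}[$R=T$ theorem]\label{main}
Let $F$ be any totally real field. Assume the following conditions, where $\omega$ is the mod $p$ cyclotomic character.
\begin{enumerate}
\item $\chi$ is totally odd.
\item $\chi|_{G_v}\neq1$ for all $v|p$.
\item If $\chi=\omega^{\pm1}$, then $\D$ is unrestricted at some place.
\end{enumerate}
If $d_2>0$, or if there is an Eisenstein series of type $\D$ (as there always is for $F=\Q$), then
$$R_\D\ \simeq\ T_\D .$$
In the remaining case the kernel of $R_\D\twoheadrightarrow T_\D$ is isomorphic to $R^\red_\D$, which is then finite and non-zero.
\end{thm}

The next theorem replaces the complete intersection property. Let $r$ and $s$ be the dimensions of the Selmer groups $H^1_\D(F,\chi)$ and $H^1_\D(F,\chi^{-1})$.

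\begin{thm}[Structure theorem]\label{struct}
Under the same conditions, there is a cusp form of type $\D$ if and only if $s\geq1$. In that case the Cohen--Macaulay type of $T^\cusp_\D$ is
$$\binom{s+d_1-d_2-1}{d_1-d_2}.$$
Thus $T_\D^\cusp$ is Gorenstein if and only if $s=1$ or $d_1=d_2$. It is a complete intersection if and only if $s=1$, or $d_1=d_2=r=1$, or $d_1=d_2=r=s=2$.
\end{thm}

Consequences for Hida's Hecke algebras and for the Eisenstein ideal are given in \S\ref{final}.

We comment on the conditions. Condition (1) is necessary for modularity, and (2) is the distinguishedness condition of \cite{Fu}. Condition (3) concerns only the representations called of residual type in \cite{Fu}, at minimal tame level. Without it we prove only that the kernel of $R_\D\to T_\D$ is finite. We assume no modular lifting, no Ihara lemma and no Taylor--Wiles hypothesis. We do not treat $p=2$, nor flat deformations which are not nearly ordinary. For reducible $\bar\rho$ the latter exist only if $F_v\neq\Q_p$.

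The proof rests on the shape of the equations. The upper right and lower left entries of a deformation depend on vectors of parameters $b$ and $c$, of lengths $r$ and $s$. These satisfy relations $Mb=0$ and $Nc=0$, and the traces see only the matrix $X=b\,{}^tc$. So $R_\D$ is a specialization of the ring defined by
$$MX=0,\qquad X\,{}^tN=0,\qquad \operatorname{rank}X\leq1 .$$
The main component of this scheme is a variety of complexes, which is Cohen--Macaulay \cite{Ke,DCS}. Euler characteristic formulas show that the number of specializing equations equals its relative dimension, however large $r$ and $s$ are.

We use this twice. Irreducibility of the variety gives the connectedness needed for the method of Skinner--Wiles, with no bound on Selmer groups. This yields the finiteness of $R_\D$ and the modularity of its points. The Cohen--Macaulay property then controls the torsion, as in \cite{Sn} for irreducible $\bar\rho$. It is the integral statements that we put forward as new.

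The paper is arranged as follows. The commutative algebra is in \S\ref{alg}, and the presentation of deformation rings is in \S\ref{gal}. The Hecke modules are introduced in \S\ref{aut}. In \S\ref{tw} we patch at a prime of dimension one as in \cite{SW2}, combined with Taylor's method \cite{Ta} as in \cite{Th,Pa}. Finiteness and modularity are proved in \S\ref{fin}, and the main theorems in \S\ref{final}.

\section{Conventions}

$F$ is totally real of degree $d$, and $p$ is odd. For a place $v$, we write $G_v\supset I_v$ for the decomposition and inertia groups and $q_v$ for the order of the residue field $k(v)$. For $v|p$ we put $d_v=[F_v:\Q_p]$. The coefficient ring $\O$ is the integer ring of a $p$-adic field $E$, with uniformizer $\varpi$ and residue field $\F$. We enlarge it when convenient.

The cyclotomic character is $\varepsilon$, and $\varepsilon^{-1}$ has Hodge--Tate weight $1$. Uniformizers correspond to geometric Frobenius elements. The representation $\rho_\pi$ of a holomorphic eigenform is normalized so that the trace of Frobenius at $v$ is the eigenvalue of $T_v$. For cuspidal $\pi$ with all weights at least $2$, it is irreducible and compatible with the local Langlands correspondence at all finite places (see \cite{Sk}).

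Finitely many Galois extensions of $p$-adic completions of $F$, at places of any residue characteristics, can be realized by a totally real solvable extension \cite[Lemma 4.1.2]{CHT}. We use Langlands' base change and descent along such extensions. An irreducible two dimensional representation with distinct Hodge--Tate weights stays irreducible over any totally real Galois extension. Otherwise it would become a sum of two characters of different parallel weights, and $G_F$ cannot exchange these.

A noetherian space is \emph{connected in dimension $n$} if any two proper closed subsets which cover it meet in dimension at least $n$. We use Grothendieck's theorem \cite[XIII, 2.1]{SGA2}: the quotient of a complete noetherian local domain of dimension $n$ by $e$ non-units is connected in dimension $n-e-1$.

\section{Varieties of complexes}\label{alg}

\subsection{The generic ring}
Fix integers $d_1\geq d_2\geq0$ with $d_1\geq1$, and $r\geq d_1$, $s\geq\max(d_2,1)$. Put
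$$r'=r-d_1,\qquad s'=s-d_2,\qquad \delta=d_1-d_2 .$$
Let $P=\O[M,N,b,c]$ be the polynomial ring in the entries of an $r'\times r$ matrix $M$, an $s'\times s$ matrix $N$, and column vectors $b$, $c$ of lengths $r$, $s$. Give $b$ degree $-1$, $c$ degree $1$, and $M,N$ degree $0$. Put $\A=P/(Mb,Nc)$ and $X=(b_jc_l)$. The part of degree zero is
$$\A_0=\O[M,N,X]/(2\times2\text{ minors of }X,\ MX,\ X\,{}^tN).$$
Define $\R=\A_0$ if $d_2>0$, and $\R=\A_0/(\det N)$ if $d_2=0$.

The Cohen--Macaulay property below is known \cite{Ke,DCS}. We give a proof by Kempf's method, since we also need the canonical module.

\begin{prop}\label{generic}
\begin{enumerate}
\item $\R$ is a Cohen--Macaulay domain, flat over $\O$ of relative dimension $rr'+ss'+d_1+d_2-1$. Its canonical module is $\A_\delta$.
\item If $d_2=0$, the sequence $0\to\A_0/(X)\xrightarrow{\det N}\A_0\to\R\to0$ is exact.
\item At the maximal ideal $(\varpi,M,N,X)$, the ring $\R$ has type $\binom{s+\delta-1}{\delta}$. It is a complete intersection there exactly in the cases listed in Theorem \ref{struct}.
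\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{generic}]
On each fibre over $\O$, the locus $Mb=0$ is a vector bundle over $\{b\neq0\}$, and $\{b=0\}$ has codimension $r>r'$. So this locus is an integral complete intersection of codimension $r'$. Likewise $Nc=0$ has codimension $s'$, since $s\geq s'$. Hence $\A$ is a flat complete intersection, resolved by a Koszul complex, with canonical module $\A(r-s-r'+s')=\A(\delta)$.

Let $\mathcal X$ be the quotient of $\Spec\A\setminus\{c=0\}$ by $\mathbb G_m$. Locally over $\P^{s-1}$ it is the product of $\{Mb=0\}$ with an affine space. So it is integral, flat over $\O$ of the relative dimension in (1), and Gorenstein with dualizing sheaf $\O_{\mathcal X}(\delta)$. It is closed in $\P^{s-1}\times\Spec\O[M,N,X]$. There is an exact triangle
$$R\Gamma_{(c)}(\A)_n\longrightarrow\A_n\longrightarrow R\Gamma(\mathcal X,\O_{\mathcal X}(n)).$$

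The only local cohomology of $P$ along $(c)$ is $H^s_{(c)}(P)$. It lives in degrees $\leq-s$, and its part of degree $-s$ is free of rank one over $\O[M,N]$. The terms of the Koszul complex are sums of $P(i-j)$, placed in homological degree $i+j$, with $0\leq i\leq r'$ and $0\leq j\leq s'$. Therefore $R\Gamma_{(c)}(\A)_n=0$ for $n>-d_2$. This applies to $n=\delta$, and to $n=0$ if $d_2>0$.

If $n=d_2=0$, only $(i,j)=(0,s)$ contributes, and it does so in cohomological degree zero. So $H^0_{(c)}(\A)_0$ is free over $\O[M,N]$ on one generator, of degree $0$ in $M$ and $s$ in $N$. By Cramer's rule $\det N$ lies in this module. It has these degrees and is not divisible by $\varpi$ in $\A$, so it is a generator. This proves (2).

In all cases we have found $R\Gamma(\mathcal X,\O_{\mathcal X})=\R$ and $R\Gamma(\mathcal X,\omega_{\mathcal X})=\A_\delta$. So $\R$ is a domain, and Grothendieck duality gives the rest of (1).

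The monomials of degree $\delta$ in $c$ are minimal generators of $\A_\delta$, which gives the type. So a complete intersection must have $s=1$ or $\delta=0$. If $s=1$, then $\R=\O[M,X]/(MX)$ is a complete intersection. So is $\R=\O[N,X]/(X\,{}^tN)$ when $\delta=0$ and $r=1$. Finally suppose $\delta=0$ and $r,s\geq2$. Then $\R$ is defined by $\binom r2\binom s2+r's+s'r$ independent quadrics, and has codimension $(r-1)(s-1)+r'+s'$. These numbers agree exactly when $r=s=2$ and $r'=s'=0$.
\end{proof}

\subsection{Connectedness-flatness criterion}
Let $\Lambda$ be a power series ring in $m\geq0$ variables over $\O$. Gradings of complete local rings are understood topologically.

\begin{dfn}\label{pres}
A presentation of type $(d_1,d_2)$ over $\Lambda$ is a graded quotient
$$A=\Lambda[[t_1,\dots,t_g,b_1,\dots,b_r,c_1,\dots,c_s]]/(f_1,\dots,f_{g+d_1+d_2-1},\ \tilde Mb,\ \tilde Nc).$$
Here $t,b,c$ have degrees $0,-1,1$, and $\tilde M$, $\tilde N$ are matrices of sizes $(r-d_1)\times r$ and $(s-d_2)\times s$. Their entries and the $f_i$ are non-units of degree $0$.

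We put $R=A_0$, $I=(b_jc_l)\subset R$ and $R^\red=R/I$. We put $R^\cusp=R$ if $d_2>0$, and $R^\cusp=R/(\det\tilde N)$ if $d_2=0$.
\end{dfn}

If $s=0$, then $R=R^\red$ and $R^\cusp=0$. In all cases Cramer's rule shows that $\Spec R=\Spec R^\cusp\cup\Spec R^\red$.

\begin{thm}\label{crit}
Assume $s\geq1$.
\begin{enumerate}
\item The quotient of $R^\cusp$ by $e$ non-units is connected in dimension $m-e$.
\item If $R^\cusp$ is finite over $\Lambda$, it is free over $\Lambda$. Its canonical module is then $A_\delta$, and the conclusions of Proposition \ref{generic}(3) hold for it.
\item If moreover $d_2=0$, then $0\to R^\red\xrightarrow{\det\tilde N}R\to R^\cusp\to0$ is exact.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $\mathcal S$ be the completion of $\R\otimes_\O\Lambda[t]$ at the origin. Since $\R$ is a domain graded by the degree in $M,N,X$, the ring $\mathcal S$ is a domain. It is Cohen--Macaulay of dimension $1+m+n$, where $n=rr'+ss'+g+d_1+d_2-1$. The ring $R^\cusp$ is its quotient by $n$ elements, namely the $f_i$ and the entries of $M-\tilde M$ and $N-\tilde N$. Grothendieck's theorem gives (1).

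If $R^\cusp$ is finite over $\Lambda$, these $n$ elements together with regular parameters of $\Lambda$ form a system of parameters of $\mathcal S$, hence a regular sequence. This gives (2). Since the $n$ elements are regular on $\mathcal S$, the sequence of Proposition \ref{generic}(2) stays exact when we complete it and divide by them. This gives (3).
\end{proof}

\section{Galois deformations}\label{gal}

From now on $\bar\rho=\mathrm{diag}(\chi_1,\chi_2):G_F\to\GL_2(\F)$ satisfies conditions (1) and (2) of Theorem \ref{main}.

\subsection{Deformation types}
For a finite set $S$ of finite places prime to $p$, let $\Gamma$ be the Galois group over $F$ of the maximal extension of $F(\bar\rho)$ unramified outside $S$, $p$ and $\infty$. In the language of \cite{Fu}, liftings which factor through $\Gamma$ are unrestricted at $S$, and finite at the other places prime to $p$.

\begin{dfn}\label{type}
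A nearly ordinary deformation type $\D$ consists of:
\begin{itemize}
\item a set $S$ as above, and a lifting $\psi:\Gamma\to\O^\times$ of $\det\bar\rho$ which is a power of $\varepsilon$ times a character of finite order;
\item for each $v|p$, an index $i(v)\in\{1,2\}$ and a de Rham lifting $\kappa_v$ of $\chi_{i(v)}|_{G_v}$ such that all Hodge--Tate weights of $\psi\kappa_v^{-2}$ are positive;
\item for each $v|p$, a label $\mathbf{n.o.}$ or $\mathbf{n.o.f.}$, the second being allowed only if $\kappa_v^2\psi^{-1}=\varepsilon$ on $I_v$.
\end{itemize}
A lifting $\rho$ of $\bar\rho$ to $\Gamma$ is of type $\D$ if $\det\rho=\psi$ and, for each $v|p$, there is a $G_v$-stable line on which $G_v$ acts by a lifting of $\chi_{i(v)}$ equal to $\kappa_v$ on $I_v$. For the label $\mathbf{n.o.f.}$ we also require the Kummer class of the resulting extension on $I_v$ to have valuation zero.
\end{dfn}

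The line is unique by condition (2). We have $d_i=\sum_{i(v)=i}d_v$. The Selmer group $H^1_\D(F,\chi)\subset H^1(\Gamma,\chi)$ consists of the classes which are trivial at the $v|p$ with $i(v)=2$, and have valuation zero at the $\mathbf{n.o.f.}$ places with $i(v)=1$. The group $H^1_\D(F,\chi^{-1})$ is defined symmetrically.

Put
$$\Lambda=\O\Big[\!\Big[\prod_{v|p}\O_{F_v}^\times/\text{torsion}\Big]\!\Big]\simeq\O[[Y_1,\dots,Y_d]].$$
If all labels are $\mathbf{n.o.}$, we define a type $\D^\Lambda$ over $\Lambda$ by multiplying each $\kappa_v|_{I_v}$ by the tautological character.

\subsection{Deformation rings}
Fix a complex conjugation $\tau$. Let $A_\D$ represent the liftings
$$\rho=\begin{pmatrix}a&b\\c&a'\end{pmatrix}$$
of type $\D$ for which $\rho(\tau)$ is diagonal. The diagonal torus fixes $\bar\rho$ and preserves all the conditions. So $A_\D$ is graded, with $a(g),a'(g)$ of degree $0$, $b(g)$ of degree $-1$ and $c(g)$ of degree $1$.

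\begin{dfn}
$R_\D$ is the part of degree zero of $A_\D$. We let $I$ be its ideal generated by all $b(g)c(h)$, and put $R^\red_\D=R_\D/I$. The same definitions apply to $\D^\Lambda$.
\end{dfn}

This way of imposing local conditions on a ring of traces follows Wake--Wang-Erickson \cite{WW2}. We call a point of $\Spec R_\D$ \emph{reducible} if $I$ vanishes there, and \emph{irreducible} otherwise.

\begin{lem}\label{basic}
Let $(A,R)$ be the rings of type $\D$ or $\D^\Lambda$.
\begin{enumerate}
\item $R$ is topologically generated by traces over the coefficient ring, and $R^\red$ represents the diagonal liftings.
\item $R^\red_\D$ is finite over $\O$. If it has a point of characteristic zero, it is flat and reduced.
\item Let $x:R\to\O'$ be an irreducible point, where $\O'$ is the integer ring of a local field $K$. After a finite extension of $K$, the point $x$ lifts to $A$ and gives a representation $\rho_x$. There is a representation with the universal trace over a localization $R[1/\beta]$ with $x(\beta)\neq0$. The continuous $\O$-derivations $R\to K$ inject into $H^1(\Gamma,\ad^0\rho_x\otimes K)$, and up to scalars they come from liftings over $\O'[\epsilon]$ of the given type.
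\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{basic}]
The elements $a(g),a'(g)$ are $(\tr\rho(g)\pm\tr\rho(\tau g))/2$, and $b(g)c(h)=a(gh)-a(g)a(h)$. This gives (1).

Two diagonal liftings of type $\D$ differ by a character of the Galois group $C$ of the maximal abelian $p$-extension of $F$ unramified outside $S$. This group is finite. So $R^\red_\D/\varpi\simeq\F[C]$, and a point over $\O'\supset\O$ gives $R^\red_\D\otimes\O'\simeq\O'[C]$. This proves (2).

For (3), choose $\beta=b_0c_0$ with $b_0=b(g_0)$, $c_0=c(h_0)$ and $x(\beta)\neq0$. The direct sum $A'=\bigoplus A_n$ is a finitely generated $R$-algebra with completion $A$, and
$$A'[1/\beta]=R[1/\beta][b_0^{\pm1}].$$
Setting $b_0=1$ gives the representation over $R[1/\beta]$. All the $x(b(g)c(h))$ have positive valuation. So after a ramified quadratic extension we can choose the value of $b_0$ such that all $b(g)$ and $c(h)$ have positive valuation. This lifts $x$.

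A derivation of $R$ extends to $A'$ with $b_0\mapsto0$. A multiple of it is integral, and so extends to $A$. If the resulting cocycle is a coboundary, the derivation kills all traces, so it is zero.
\end{proof}

The same rescaling shows that an irreducible $p$-adic representation with reduction $\bar\rho$ which satisfies the conditions of $\D$ defines a point of $R_\D$. A holomorphic eigenform, cuspidal or Eisenstein, is \emph{of type $\D$} if its Galois representation defines such a point. We let $T_\D$ be the $\O$-algebra generated by the operators $T_v$, for almost all $v$, on these forms. Equivalently, it is the image of $R_\D$ in the product of copies of $\bar\Z_p$ indexed by them. Using only cusp forms gives $T^\cusp_\D$. For $\D^\Lambda$ we use the forms of all discrete infinity types, and obtain Hida's nearly ordinary Hecke algebras.

\subsection{Generators and relations}

\begin{prop}\label{present}
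Assume condition (3) of Theorem \ref{main}. Then $A_\D$ has a presentation of type $(d_1,d_2)$ over $\O$, with $r=\dim H^1_\D(F,\chi)$ and $s=\dim H^1_\D(F,\chi^{-1})$. The same holds for $A_{\D^\Lambda}$ over $\Lambda$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{present}]
All variables and relations below are homogeneous of degree $-1$, $0$ or $1$. These degrees correspond to the summands $W=\chi,\,1,\,\chi^{-1}$ of $\ad^0\bar\rho$. The \emph{excess} of a presentation is the triple which records, in these three degrees, the number of variables minus the number of relations.

\emph{Local rings.} Let $v|p$, and suppose $i(v)=1$. A local lifting of the given type is uniquely of the form
$$\begin{pmatrix}1&0\\z&1\end{pmatrix}\begin{pmatrix}\kappa_t&*\\0&\psi\kappa_t^{-1}\end{pmatrix}\begin{pmatrix}1&0\\z&1\end{pmatrix}^{-1},$$
where $\kappa_t$ is the universal unramified twist of the prescribed character. The entry $*$ is given by a cocycle in $Z^1(G_v,\kappa_t^2\psi^{-1})$.

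The cohomology of $G_v$ relative to the trivial subgroup is $Z^1$ in degree one and $H^2$ in degree two. It is computed by a perfect complex compatible with base change. So the cocycles are universally the kernel of a map of finite free modules. By Tate's local formula the ranks differ by $1+d_v$. For the label $\mathbf{n.o.f.}$, the cocycles of valuation zero form a free module of rank $1+d_v$, compatibly with base change \cite[\S2.4]{Ki2}.

So the local ring $R_v$ has a presentation of excess $(1+d_v,1,1)$. If $i(v)=2$ the excess is $(1,1,1+d_v)$. With $n_p$ the number of places above $p$, the ring $\widehat\bigotimes R_v$ has excess
$$(n_p+d_1,\ n_p,\ n_p+d_2).\leqno(*)$$

\emph{The global ring.} We follow \cite[\S4.1]{Ki1}, keeping track of degrees. Define $A^u$ in the same way as $A_\D$, but with no condition at $p$. Let $R^{\rm loc}$ be the completed tensor product of the unrestricted local lifting rings with determinant $\psi$ at the places above $p$. The map $R^{\rm loc}\to A^u$ induces on tangent spaces a map
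$$\theta:H^1(\Gamma,\ad^0\bar\rho)\longrightarrow\bigoplus_{v|p}Z^1(G_v,\ad^0\bar\rho),$$
where a class is represented by its unique cocycle vanishing at $\tau$. Write $A^u=R^{\rm loc}[[x]]/J$, with homogeneous variables $x$ dual to a basis of $\ker\theta$.

A linear form on $J/\m J$ defines an extension $B$ of $A^u$ by $\F$, as an $R^{\rm loc}$-algebra. The obstruction to lifting $\rho$ to $B$ lies in the kernel of
$$\theta^2:H^2(\Gamma,\ad^0\bar\rho)\longrightarrow\bigoplus_{v|p}H^2(G_v,\ad^0\bar\rho).$$
If it vanishes, a lifting differs from the local liftings given by $R^{\rm loc}\to B$ by an element of $\coker\theta$. If this vanishes too, then $B\to A^u$ has an $R^{\rm loc}$-section, and the linear form is zero by the minimality of $x$. These constructions commute with the diagonal torus. So in each degree, the excess of $A^u$ over $R^{\rm loc}$ is at least $\dim\ker\theta-\dim\coker\theta-\dim\ker\theta^2$, taken on the corresponding summand $W$.

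The degree $[F(\bar\rho):F]$ is prime to $p$, so Poitou--Tate duality and Tate's global formula hold for $\Gamma$. They show that $\theta^2$ is onto on $W$ if $W\neq\omega$ or $S\neq\emptyset$. By condition (3) it is onto. The lower bound therefore equals
$$h^1(\Gamma,W)-h^2(\Gamma,W)-\sum_{v|p}(1+d_v).$$
Here $h^1-h^2$ is $d$ for the totally odd characters $\chi^{\pm1}$, and $1$ for the trivial character. So the relative excess is at least $(-n_p,\,1-d-n_p,\,-n_p)$.

Since $A_\D=A^u\hat\otimes_{R^{\rm loc}}\widehat\bigotimes R_v$, adding $(*)$ gives a presentation of excess at least $(d_1,1-d,d_2)$. A relation of degree $\pm1$ with a unit linear coefficient can be removed together with one variable. When none is left, the variables of degrees $-1$ and $1$ are dual to bases of the two Selmer groups. Adding zero relations if necessary, we obtain Definition \ref{pres}. The argument over $\Lambda$ is the same.
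\end{proof}

\section{Nearly ordinary automorphic representations}\label{aut}

\subsection{Eisenstein congruences}
We need one cusp form to start from. Arguments of the following kind appear in \cite{SW2,Pa}.

\begin{lem}\label{eis}
Over some totally real solvable extension of $F$, over which condition (2) still holds, there is a cuspidal $\pi_0$ of parallel weight at least $2$ with reduction $\bar\rho$, which is ordinary at each $v|p$ with unramified subcharacter lifting $\chi_{i(v)}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{eis}]
For $v|p$ choose a Frobenius lifting $g\in G_v$ with $\chi(g)\neq1$, and let $n$ be the order of $\bar\rho(g)$. Take the fixed field of $g$ in the compositum of $F_v(\bar\rho)$ and the unramified extension of degree $n$. Over this field $\bar\rho$ is unramified and $\chi\neq1$. So after a solvable extension the Teichm\"uller liftings $\tilde\chi_i$ are unramified at $p$. Let $\mathfrak n$ be the product of their conductors.

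We use two consequences of the ampleness of the Hodge bundle on the minimal compactification \cite{Ch}. First, a mod $\varpi$ cusp form of parallel weight and level prime to $p$ lifts to a cusp form, after multiplication by a power of the Hasse invariant. Second, for every $N$ there is a form $\Theta$ of positive parallel weight divisible by $p-1$ whose $q$-expansions are $1$ modulo $p^N$.

Suppose $d_2=0$. Take $k\geq3$ with $k\equiv1\bmod p-1$. Let $G$ be the Eisenstein series of level $\mathfrak n$ with eigenvalues $\tilde\chi_1(v)+\tilde\chi_2(v)q_v^{k-1}$. Choose a prime $y$ which splits completely in the narrow ray class field modulo $\mathfrak np^N$. Let $G'$ be the form with coefficients $c(\mathfrak a,G)-c(\mathfrak a/y,G)$. Its first coefficient is $1$. Each of its constant terms is $0$, or $1-q_y^{-k}$ times a constant term of $G$. So for large $N$ it reduces to a non-zero cusp form. Lift this form and apply the Deligne--Serre lemma, including the operators $T_v$ for $v|p$, whose eigenvalues are $\chi_1(v)$ modulo $\varpi$. This gives $\pi_0$.

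Suppose $d_2>0$. Let $G$ be the Eisenstein series of weight one attached to $(\tilde\chi_1,\tilde\chi_2)$, stabilized so that $U_v=\tilde\chi_{i(v)}(v)$ for $v|p$. For large $N$, the non-constant coefficients of $\Theta G$ and $G$ are congruent. The Deligne--Serre lemma gives an eigenform of weight at least $2$ with congruent eigenvalues. If it were an Eisenstein series, its unit $U_v$-eigenvalues would be the values of the same one of its two characters at every $v|p$. This is impossible, since both indices $i(v)$ occur and $\chi(v)\neq1$.
\end{proof}

\subsection{Hecke modules}\label{hecke}
In this subsection and in \S\ref{tw}, all labels are $\mathbf{n.o.}$, and we assume the following.
\begin{itemize}
\item[{\bf B1}] $d$ is even, $S\neq\emptyset$, and $\bar\rho$ and $\psi$ are unramified outside $p$.
\item[{\bf B2}] For $v\in S$, we have $q_v\equiv1\bmod p$ and $\bar\rho|_{G_v}$ is trivial.
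\item[{\bf B3}] $d>4|S|+3$, and $d_v>2|S|+1$ for all $v|p$.
\item[{\bf B4}] There is a $\pi_0$ over $F$ as in Lemma \ref{eis}, unramified outside $S$ and $p$, with Iwahori fixed vectors at $S$.
\end{itemize}

For $v\nmid p$, let $\varphi_v$ be a Frobenius lifting and $\sigma_v$ a generator of the pro-$p$ quotient of $I_v$. Let $Q$ be a finite set of places outside $S$ with $q_v\equiv1\bmod p$. Let $\Delta_Q=\prod_{v\in Q}\Delta_v$, where $\Delta_v$ is the $p$-part of $k(v)^\times$. Let $R_Q$ be the ring $R_{\D^\Lambda}$ with $S$ replaced by $S\cup Q$. For a $p$-th root of unity $\zeta\in\O$, put
$$R_Q^\zeta=R_Q/(\tr\rho(\sigma_v)-\zeta-\zeta^{-1}:v\in S).$$
We omit $Q$ when it is empty.

Consider the totally definite quaternion algebra over $F$ which is split at all finite places. At $v\in S$ we take Iwahori level, with the character of the ratio of the diagonal entries that corresponds to $\sigma_v\mapsto\zeta$. At $v\in Q$ we take the kernel of the map from the Iwahori subgroup to $\Delta_v$ given by this ratio. At the other places prime to $p$ the level is maximal, with one possible exception.

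The exception serves to make the isotropy groups, modulo the centre, of order prime to $p$. An element of order $p$ can exist only if $[F(\mu_p):F]=2$, and it then generates $F(\mu_p)$. In that case, if $\chi=\omega$, no $v|p$ splits in $F(\mu_p)$, so no such element lies in a deep enough Iwahori subgroup at $v$. If $\chi\neq\omega$, we impose Iwahori level at a place $y$ with $\omega(\varphi_y)=-1\neq\chi(\varphi_y)$. This adds no new eigensystem lifting $\bar\rho$.

Let $M_Q^\zeta$ be the Pontryagin dual of the nearly ordinary $E/\O$-valued forms of this level and of infinite level at $p$. We fix the central character $\psi\varepsilon$, and the characters $\kappa_v$ on the torsion of $\O_{F_v}^\times$. We localize at the maximal ideal given by $\bar\rho$ and the indices $i(v)$. Hida's theory \cite{Hi} and local-global compatibility give the following.
\begin{itemize}
\item[{\bf H1}] $M_Q^\zeta$ is finite free over $\Lambda[\Delta_Q]$. Its $\Delta_Q$-coinvariants form the module of Iwahori level at $Q$. Its reduction modulo $\varpi$ depends only on the reductions of the chosen characters, and in particular not on $\zeta$.
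\item[{\bf H2}] At each point of $\Lambda$ of discrete infinity type, $M^\zeta_Q$ specializes to the dual of the classical nearly ordinary cusp forms. These points are dense, so $R_Q^\zeta$ acts on $M_Q^\zeta$ through the Hecke operators.
\item[{\bf H3}] For $v\in Q$ and $j\in\Z$, the element $\tr\rho(\varphi_v\sigma_v^j)$ acts as $U_v\langle\sigma_v\rangle^j+\psi(\varphi_v)U_v^{-1}\langle\sigma_v\rangle^{-j}$. Here $\langle\sigma_v\rangle$ is a generator of $\Delta_v$.
\end{itemize}

By {\bf B4}, the Jacquet--Langlands correspondence and {\bf H1}, the module $M^1$ is non-zero. Its support $Z\subset\Spec R^1$ is finite over $\Lambda$, and all components of $Z$ have dimension $d+1$.

\section{Construction of Taylor--Wiles systems}\label{tw}

The following terminology is adapted from \cite{SW2}.

\begin{dfn}
A prime $\q\in Z$ is nice if it is irreducible, $\dim R^1/\q=1$, it contains $\varpi$ and $\tr\rho(\varphi_v)-2$ for all $v\in S$, and the tautological character of $\O_{F_v}^\times$ is non-trivial modulo $\q$ for all $v|p$.
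\end{dfn}

\begin{thm}\label{patch}
If $\q$ is nice, every prime of $R^1$ contained in $\q$ lies in $Z$.
\end{thm}

We localize at $\q$ first and patch afterwards. The residue field is then infinite, which an ultraproduct can accommodate. In this order no estimates for torsion in Selmer groups are needed.

By Lemma \ref{basic}, after enlarging $\O$ the prime $\q$ gives $\rho:\Gamma\to\GL_2(\F[[T]])$. Put $K=\F((T))$ and $V=\ad^0\rho\otimes K$. Since $K$ has finitely many quadratic extensions, we may assume that it contains all eigenvalues of $\rho$.

\subsection{Chebotarev density argument}
For $v|p$, let $\eta_v$ be the ratio of the two diagonal characters of $\rho|_{G_v}$. It has infinite order, because $1+T\F[[T]]$ is torsion free.

\begin{lem}\label{dense}
Every open subgroup of $G_F$ has Zariski dense image in $\PGL_2$ over $K$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{dense}]
The representation $\rho$ is absolutely irreducible with infinite projective image. So if the lemma fails, then $\rho\simeq\rho\otimes\nu$ for a quadratic character $\nu$. Reducing the traces gives $\nu=\chi$, so $\nu|_{G_v}\neq1$ for $v|p$. Then $\eta_v=\nu|_{G_v}$, which is absurd.
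\end{proof}

For $v|p$, let $L_v\subset H^1(G_v,V)$ consist of the classes of deformations which keep a stable line, with constant character on the torsion of $\O_{F_v}^\times$. The groups $H^0$ and $H^2$ of $\eta_v^{\pm1}$ vanish. The diagonal character contributes $1+d_v$ dimensions, and the extension class contributes $d_v-1+h^0(G_v,V)$. So
$$\dim L_v=h^0(G_v,V)+2d_v.$$
Let $H_Q\subset H^1(F,V)$ be the Selmer group with condition $L_v$ at $v|p$, condition $0$ at $S$, no condition at $Q$, and the unramified condition elsewhere. Let $H_Q^\perp\subset H^1(F,V(1))$ be the dual Selmer group, and put $h=\dim_KH_\emptyset^\perp$.

\begin{lem}\label{cheb}
For each $n\geq1$ there is a set $Q_n$ of $h$ places, with $q_v\equiv1\bmod p^n$ and $\rho(\varphi_v)$ regular semisimple, such that
$$\dim H_{Q_n}+\sum_{v\in S}h^0(G_v,V)=d+h .$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{cheb}]
Let $\xi$ be a cocycle with non-zero class in $H^1(\Gamma,V(1))$. Put $G_n=G_{F(\mu_{p^n})}$. Suppose that $\tr(\xi(g)\rho(g))=0$ for all $g\in G_n$ with $\rho(g)$ regular semisimple. By Lemma \ref{dense} such $g$ are dense in $G_n$. So the deformation $(1+\epsilon\xi)\rho$ of $\rho|_{G_n}$ has constant trace, and it is trivial because $\rho|_{G_n}$ is absolutely irreducible. As $V^{G_n}=0$, the class of $\xi$ is zero, a contradiction.

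So there is a regular semisimple $g\in G_n$ with $\tr(\xi(g)\rho(g))\neq0$. This is an open condition. By Chebotarev's theorem there are infinitely many places $v$ of the required kind at which $\xi$ is locally non-trivial. The unramified part of $H^1(G_v,V(1))$ is a line. So $h$ such places make $H^\perp_{Q_n}=0$.

Now apply the Greenberg--Wiles formula, which passes to $K$-coefficients by taking limits. The global invariants vanish. The places above $p$ contribute $2d$ and the infinite places contribute $-d$. Each place of $Q_n$ contributes $1$, and each $v\in S$ contributes $-h^0(G_v,V)$.
\end{proof}

\subsection{Local deformation spaces}
Let $W$ be the $\O$-scheme of families of pairs of $2\times2$ matrices $(\varphi_v,\sigma_v)_{v\in S}$ with
$$\det\varphi_v=\psi(\varphi_v),\qquad\det\sigma_v=1,\qquad\varphi_v^{-1}\sigma_v\varphi_v=\sigma_v^{q_v}.$$
Let $W^\zeta\subset W$ be defined by $\tr\sigma_v=\zeta+\zeta^{-1}$ for all $v$. The next lemma is Taylor's \cite[\S3]{Ta}, with a general residue field.

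\begin{lem}\label{local}
Let $\O'\supset\O$ be a complete discrete valuation ring with uniformizer $\varpi$. Let $\mathcal W^\zeta$ be the completed local ring of $W^\zeta_{\O'}$ at a rational point of the special fibre where all the matrices are unipotent. Then every component of $\Spec\mathcal W^\zeta$ has dimension $1+3|S|$ and a generic point of characteristic zero.
\begin{enumerate}
\item If $\zeta\neq1$, then $\Spec\mathcal W^\zeta$ is irreducible.
\item Each generic point of $\Spec\mathcal W^1/\varpi$ lies on only one component of $\Spec\mathcal W^1$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{local}]
Let $\zeta\neq1$. Then $\sigma_v^p=1$, so the two matrices commute. Add the datum of a common stable line on which $\sigma_v$ acts by $\zeta$. This gives a proper surjection $\tilde W\to W^\zeta$. Each factor of $\tilde W$ is locally the product of an affine line with the hypersurface
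$$y\,(\alpha-\psi(\varphi_v)\alpha^{-1})=x\,(\zeta-\zeta^{-1}).$$
So $\tilde W_{\O'}$ is flat of relative dimension $3|S|$ and Cohen--Macaulay, with smooth generic fibre and reduced special fibre. Hence it is normal, and by excellence so is its pullback to $\mathcal W^\zeta$. The reduced closed fibre of this pullback is a product of points and projective lines. So the pullback is connected, hence irreducible. This proves (1).

Each factor of $W^1$ is the union of the locus $\sigma_v=1$ and the closure of the locus where $\sigma_v\neq1$. On the second locus $\varphi_v$ preserves the fixed line of $\sigma_v$, with eigenvalue ratio $q_v$. Both loci, with their reduced structure, are smooth over $\O$ of relative dimension $3$. So $W^1_{\red}$ is flat and equidimensional, and is smooth on a dense open subset of its special fibre. The completion map is regular, so (2) follows.
\end{proof}

\subsection{Proof of Theorem \ref{patch}}
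\emph{Localization.} For a complete local $\O$-algebra $B$ with a local homomorphism to $\F[[T]]$, let $B^\sharp$ be the completed local ring of $B[[T]]$ at the kernel of $B[[T]]\to\F[[T]]$. Then $\O^\sharp$ is a complete discrete valuation ring with uniformizer $\varpi$ and residue field $K$. The ring $\Lambda^\sharp$ is a power series ring in $d$ variables over $\O^\sharp$. The tangent space of $B^\sharp$ over $\O^\sharp$ is the space of continuous $\O$-derivations $B\to K$.

Take $Q=Q_n$. By Lemma \ref{basic}(3), $R_Q^\sharp$ carries a representation lifting a conjugate of $\rho$. For $v\in Q$, diagonalize $\rho(\varphi_v)$ over $R_Q^\sharp$. The residual eigenvalues are distinct and $q_v=1$ in $K$. So the tame relation and Nakayama's lemma force $\rho(\sigma_v)$ to be diagonal. Let $\alpha_v$ and $u_v$ be the first diagonal entries of these two matrices. The $u_v$ make $R_Q^\sharp$ an algebra over $\Lambda^\sharp[\Delta_Q]$, and its quotient by the augmentation ideal is $R_\emptyset^\sharp$.

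By {\bf H3} with $j=0$, the operator $U_v$ on $M_Q^\zeta\otimes_{R_Q}R_Q^\sharp$ satisfies a quadratic equation with residually distinct roots. Let $N_n^\zeta$ be the direct summand on which $U_v=\alpha_v$ for all $v\in Q$. By {\bf H3} with $j=1$, we have $\langle\sigma_v\rangle=u_v$ on it. It is a direct summand of $M_Q^\zeta\otimes_\Lambda\Lambda^\sharp$, so it is finite free over $\Lambda^\sharp[\Delta_Q]$.

For $v\in Q$, the element $q_vT_v^2-(1+q_v)^2\psi(\varphi_v)$ is a unit at $\q$. Up to a unit it is the determinant of the composite of the two degeneracy maps with their adjoints, and it kills the forms which are new at $v$. So after localization, the module of Iwahori level at $v$ is the sum of two copies of the spherical one, one for each eigenvalue of $U_v$. It follows that
$$(N_n^\zeta)_{\Delta_Q}\simeq M^\zeta\otimes_{R_\emptyset}R_\emptyset^\sharp .$$In particular the rank of $N_n^\zeta$ is positive and independent of $n$.

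Adjoin $3|S|$ framing variables, which are coordinates on the formal group of $\PGL_2^S$, and denote the results by $R_n^\square$ and $N_n^{\zeta,\square}$. Conjugating the local matrices by the frames gives a map $\mathcal W\to R_n^\square$, where $\mathcal W$ is a completed local ring of $W_{\O^\sharp}$. Since $\q$ is nice, the matrices at its closed point are unipotent.

By Lemma \ref{basic}(3), a relative tangent vector is determined by a class in $H_{Q_n}$ together with a trivialization of that class at each $v\in S$. So Lemma \ref{cheb} gives surjections
$$\mathcal W[[x_1,\dots,x_{d+h}]]\twoheadrightarrow R_n^\square .$$
The action of $\mathcal W$ on $N_n^{\zeta,\square}$ factors through $\mathcal W^\zeta$.

\emph{Passage to the limit.} We patch with a non-principal ultrafilter $\mathcal U$, as in \cite{Sz}. To complete noetherian local rings $B_n$ of bounded embedding dimension we attach the complete noetherian local ring $\varprojlim_j\prod_{\mathcal U}B_n/\m^j$, and similarly for modules with boundedly many generators (see \cite{Sc}). The constant sequence $\O^\sharp$ gives a complete discrete valuation ring $\O'$ with uniformizer $\varpi$. On constant sequences of $\O^\sharp$-algebras with residue field $K$, the operation is the completed scalar extension to $\O'$.

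The rings $\Lambda^\sharp[\Delta_{Q_n}]$, with the framing variables adjoined, give a power series ring $S_\infty$ over $\O'$ in $d+h+3|S|$ variables. We also obtain an $S_\infty$-algebra $R_\infty$, which is a quotient of $\mathcal W_{\O'}[[x]]$, and $R_\infty$-modules $N_\infty^\zeta$. These modules are non-zero and finite free over $S_\infty$, and $N_\infty^\zeta/\varpi$ does not depend on $\zeta$.

The depth of $N_\infty^\zeta$ is at least $\dim S_\infty=\dim\mathcal W^\zeta_{\O'}[[x]]$. So its support is a union of components of $\Spec\mathcal W^\zeta_{\O'}[[x]]$. For $\zeta\neq1$ the support is everything, by Lemma \ref{local}(1). Hence the support of $N_\infty^1$ contains the special fibre, and by Lemma \ref{local}(2) it is everything.

Now divide by the framing variables and the augmentation ideal. We find that $M^1\otimes_{R^1}B$ has full support over $B=(R^1)^\sharp\hat\otimes\O'$. Since $B$ is faithfully flat over $R^1_\q$, Theorem \ref{patch} follows.\qed

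\section{Finiteness and modularity}\label{fin}

\begin{prop}\label{pro}
Under {\bf B1}--{\bf B4}, every irreducible point of $\Spec R^1$ lies in $Z$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{pro}]
By Waldschmidt's theorem \cite{Wa}, the Leopoldt defect of $F$ is at most $(d-1)/2$. So the abelianization of $\Gamma$ has $\Z_p$-rank at most $(d+1)/2$. Hence the reducible locus of $\Spec R^1/\varpi$ has dimension at most $(d+1)/2<d$.

Since $S\neq\emptyset$, Proposition \ref{present} applies to $\D^\Lambda$. Put $Y=\Spec R^1\cap\Spec R_{\D^\Lambda}^\cusp$. It contains all irreducible points of $\Spec R^1$, and by the dimension bound it contains $Z$. By Theorem \ref{crit}(1), it is connected in dimension $d-|S|$.

Suppose $Y\neq Z$, and let $Z'$ be the closure of $Y\setminus Z$. Then $\dim Z\cap Z'\geq d-|S|$. Imposing $\varpi=0$, and $\tr\rho(\varphi_v)=2$ for $v\in S$, leaves a closed subset of dimension at least $d-2|S|-1$. By {\bf B3} this number exceeds $(d+1)/2$. It also exceeds $d-d_v$, which bounds the dimension of the locus in $Z$ where $\varpi=0$ and the tautological character at $v$ is trivial.

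Primes of dimension one are dense in the spectrum of a complete local domain which is not a field. So $Z\cap Z'$ contains a nice prime. By Theorem \ref{patch}, a component of $Z'$ through this prime lies in $Z$. This is a contradiction.
\end{proof}

\begin{thm}\label{finite}
Assume conditions (1) and (2) of Theorem \ref{main}. For any $\D$, the ring $R_\D$ is finite over $\O$, and every irreducible $\bar\Q_p$-point of it comes from a cusp form.
\end{thm}

\begin{proof}[Proof of Theorem \ref{finite}]
We may take all labels to be $\mathbf{n.o.}$ We make three successive totally real solvable extensions. The first is that of Lemma \ref{eis}.

The second has even degree and is split above $p$. We choose it so that {\bf B1}, {\bf B2} and {\bf B4} hold for a set $S'$ containing the places above $S$, and so that every $\bar\Q_p$-point of $R_\D$ becomes unipotently ramified at $S'$. This is possible because the eigenvalues of $\sigma_v$ are roots of unity of order bounded in terms of $q_v$.

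The third is cyclic of large prime degree $\ell$, and all places of $S'$ and all places above $p$ are inert in it. It exists by the Grunwald--Wang theorem. It preserves condition (2) and $|S'|$, and multiplies $d$ and each $d_v$ by $\ell$. So {\bf B1}--{\bf B4} hold over the resulting field $F'$. Let $R^1$ be the ring of \S\ref{hecke} for $F'$ and the restricted type.

By Proposition \ref{pro} and Lemma \ref{basic}(2), the ring $R^1/\m_\Lambda$ is artinian. Let $\mathfrak p$ be a prime of $R_\D$ containing $\varpi$. In characteristic $p$ the $\sigma_v$ act unipotently, so restriction gives a map $R^1/\m_\Lambda\to R_\D/\mathfrak p$. Thus the traces of elements of $G_{F'}$ lie in $\F$. Every $g\in G_F$ has a power in $G_{F'}$, so its trace is algebraic over $\F$, and hence lies in $\F$. Therefore $R_\D/\mathfrak p=\F$, and $R_\D$ is finite over $\O$.

An irreducible $\bar\Q_p$-point of $R_\D$ restricts to an irreducible point of $R^1$, which lies in $Z$. The restriction is modular by {\bf H2}, and we conclude by solvable descent.
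\end{proof}

\section{The main theorem}\label{final}

A reducible $\bar\Q_p$-point of $R_\D$ is a sum $\eta_1\oplus\eta_2$ of de Rham characters lifting $\chi_1$ and $\chi_2$. Such characters have parallel weights. So necessarily $d_2=0$, and $\eta_1/\eta_2$ is $\varepsilon^{k-1}$ times a character of finite order, with $k\geq2$. As $\eta_1/\eta_2$ is totally odd, these points are exactly the Eisenstein series of type $\D$. For $F=\Q$ there is one, because $\kappa_p|_{I_p}$ extends to a global lifting of $\chi_1$.

\begin{lem}\label{etale}
Assume conditions (1)--(3). Then $R_\D[1/p]$ is a product of fields, and no reducible $\bar\Q_p$-point lies on $R_\D^\cusp$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{etale}]
The algebra $R_\D[1/p]$ is artinian by Theorem \ref{finite}. Let $x$ be an irreducible point, so that $\rho_x=\rho_\pi$. The argument of Lemma \ref{dense} shows that $\pi$ has no complex multiplication.

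A nearly ordinary first order deformation of $\rho_\pi$ is de Rham, because the Hodge--Tate weights of the two characters are strictly ordered. By Lemma \ref{basic}(3), the tangent space at $x$ therefore injects into $H^1_g(F,\ad^0\rho_\pi)$, with no condition outside $p$. The local components of $\pi$ are generic, so this group equals $H^1_f(F,\ad^0\rho_\pi)$ (see \cite[\S1]{Al}). Newton--Thorne \cite{NT} proved that the latter vanishes for every regular algebraic cuspidal $\pi$ on $\GL_2$ over a totally real field without complex multiplication. So the local ring at $x$ is a field.

Let $x=\eta_1\oplus\eta_2$ be a reducible point, and suppose that $\det\tilde N(x)=0$. Choose a non-zero vector $c^0$ in the kernel of $\tilde N(x)$. Then $b\mapsto0$, $c\mapsto\epsilon c^0$ defines a lower triangular first order deformation of type $\D$. Its cocycle is non-zero and vanishes at $\tau$. So it gives a non-zero class in $H^1(\Gamma,\eta_2/\eta_1)$, with $\bar\Q_p$-coefficients.

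This class is trivial at $v|p$, by the existence of the stable line. It is trivial at $v\nmid p$, because $\eta_2/\eta_1$ is locally neither $1$ nor $\varepsilon$. By Poitou--Tate duality it follows that $H^2(\Gamma,\varepsilon\eta_1/\eta_2)\neq0$. This contradicts Soul\'e's theorem \cite{So} that $H^2(\O_L[1/np],\Q_p(k))=0$ for every number field $L$, every $n\geq1$ and every $k\geq2$.

So $\det\tilde N$ is a unit at $x$. Since it kills $I$, the local ring at $x$ is that of $R_\D^\red$, which is a field by Lemma \ref{basic}(2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{struct}]
If $s=0$, then $d_2=0$ and $R_\D=R_\D^\red$. There is no cusp form of type $\D$, and Lemma \ref{basic}(2) gives the result. So assume $s\geq1$, in which case $R_\D^\cusp\neq0$.

By Proposition \ref{present}, Theorem \ref{finite} and Theorem \ref{crit}(2), the ring $R_\D^\cusp$ is finite free over $\O$. By Lemma \ref{etale} it is reduced, and its $\bar\Q_p$-points are exactly the irreducible points of $R_\D$. These are the cusp forms of type $\D$. Hence
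$$R_\D^\cusp\simeq T_\D^\cusp .$$
Theorem \ref{struct} now follows from Theorem \ref{crit}(2). If $d_2>0$, then $R_\D=R_\D^\cusp$, and Theorem \ref{main} is proved.

If $d_2=0$, Theorem \ref{crit}(3) gives an exact sequence
$$0\longrightarrow R_\D^\red\longrightarrow R_\D\longrightarrow T_\D^\cusp\longrightarrow0 .$$
If there is an Eisenstein series of type $\D$, then $R_\D^\red$ is flat. So $R_\D$ is flat and reduced, all its $\bar\Q_p$-points are modular, and $R_\D\simeq T_\D$. If there is none, then $R_\D^\red$ has finite length and $T_\D=T_\D^\cusp$.
\end{proof}

When condition (3) fails, $R_\D$ is a quotient of a ring for which it holds. So $R_\D[1/p]\simeq T_\D[1/p]$, and the kernel of $R_\D\to T_\D$ is finite.

\begin{cor}\label{hida}
Assume conditions (1)--(3), and that all labels are $\mathbf{n.o.}$ Then $R^\cusp_{\D^\Lambda}$ is isomorphic to Hida's cuspidal Hecke algebra $T^\cusp_{\D^\Lambda}$. If $d_2>0$ or $F=\Q$, then also $R_{\D^\Lambda}\simeq T_{\D^\Lambda}$.
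\end{cor}

\begin{proof}[Proof of Corollary \ref{hida}]
By Theorem \ref{finite} and Nakayama's lemma, $R^\cusp_{\D^\Lambda}$ is finite over $\Lambda$. So it is free by Theorem \ref{crit}(2). For $F=\Q$ the ring $R_{\D^\Lambda}^\red\simeq\Lambda[C]$ is free, and so is $R_{\D^\Lambda}$ by Theorem \ref{crit}(3). A free $\Lambda$-module injects into the product of its specializations of discrete infinity type. We have identified each of these with a Hecke algebra.
\end{proof}

For $F=\Q$, Wake--Wang-Erickson \cite{WW1} obtained such an isomorphism under hypotheses on class groups.

Finally, suppose $d_2=0$, and let $\eta_1\oplus\eta_2$ be the universal diagonal lifting. Let $\mathfrak X$ be the Pontryagin dual of the group of classes in
$$H^1\big(\Gamma,\Hom_\O(R_\D^\red,E/\O)\otimes\eta_2/\eta_1\big)$$
which are trivial at all $v|p$. The image of $I$ in $T_\D^\cusp$ is the Eisenstein ideal.

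\begin{cor}\label{eisideal}
Assume conditions (1)--(3) and $d_2=0$, and put $\mathbb T=T_\D^\cusp$. Then
$$\mathbb T/I\simeq R_\D^\red/\Fitt(\mathfrak X),\qquad\Hom_\O(\mathbb T,\O)\otimes_{\mathbb T}\mathbb T/I\simeq\Sym^d_{R_\D^\red}\mathfrak X .$$
\end{cor}

\begin{proof}[Proof of Corollary \ref{eisideal}]
Write $A=A_\D$. For an $R^\red_\D$-module $L$ of finite length, maps $A_1/IA_1\to L$ correspond to lower triangular liftings of type $\D$ over $R_\D^\red\oplus L$. These correspond to classes with values in $L\otimes\eta_2/\eta_1$ which are trivial at $p$. So $\mathfrak X\simeq A_1/IA_1$, and this module is presented over $R_\D^\red$ by the square matrix $\tilde N$. The first isomorphism follows from $\mathbb T=R_\D/(\det\tilde N)$. For the second, the canonical module of $\mathbb T$ is $A_d$, and $A_d/IA_d=\Sym^d(A_1/IA_1)$.
\end{proof}

\begin{thebibliography}{HWW}
\bibitem[Al]{Al} Allen, P.: Deformations of polarized automorphic Galois representations and adjoint Selmer groups. Duke Math. J. 165 (2016).
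\bibitem[BK]{BK} Berger, T., Klosin, K.: On deformation rings of residually reducible Galois representations and $R=T$ theorems. Math. Ann. 355 (2013).
\bibitem[CE]{CE} Calegari, F., Emerton, M.: On the ramification of Hecke algebras at Eisenstein primes. Invent. Math. 160 (2005).
\bibitem[Ch]{Ch} Chai, C.-L.: Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces. Ann. of Math. 131 (1990).
\bibitem[CHT]{CHT} Clozel, L., Harris, M., Taylor, R.: Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. Publ. Math. IH\'ES 108 (2008).
\bibitem[DCS]{DCS} De Concini, C., Strickland, E.: On the variety of complexes. Adv. in Math. 41 (1981).
\bibitem[DT]{DT} Dotto, A., Thorne, J.: On the modularity of residually reducible Galois representations of rank 2. arXiv:2610.41764.
\bibitem[Fu]{Fu} Fujiwara, K.: Deformation rings and Hecke algebras in the totally real case. arXiv:math/0602606.
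\bibitem[Gr]{SGA2} Grothendieck, A.: Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2). North-Holland, 1968.
\bibitem[Hi]{Hi} Hida, H.: On nearly ordinary Hecke algebras for $\GL(2)$ over totally real fields. Adv. Stud. Pure Math. 17 (1989).
\bibitem[HWW]{HWW} Hsu, C., Wake, P., Wang-Erickson, C.: Explicit non-Gorenstein $R=T$ via rank bounds I: Deformation theory. arXiv:2209.00536.
\bibitem[Ke]{Ke} Kempf, G.: Images of homogeneous vector bundles and varieties of complexes. Bull. Amer. Math. Soc. 81 (1975).
\bibitem[Ki1]{Ki1} Kisin, M.: Modularity of 2-dimensional Galois representations. Current Developments in Mathematics 2005.
\bibitem[Ki2]{Ki2} Kisin, M.: Modularity of 2-adic Barsotti--Tate representations. Invent. Math. 178 (2009).
\bibitem[LMP]{LMP} Lang, J., M\"uller, K., Palvannan, B.: Modularity theorems for Eisenstein congruences in prime-power level. arXiv:2608.20125.
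\bibitem[NT]{NT} Newton, J., Thorne, J.: Adjoint Selmer groups of automorphic Galois representations of unitary type. J. Eur. Math. Soc. 25 (2023).
\bibitem[Pa]{Pa} Pan, L.: The Fontaine--Mazur conjecture in the residually reducible case. J. Amer. Math. Soc. 35 (2022).
\bibitem[Sz]{Sz} Scholze, P.: On the $p$-adic cohomology of the Lubin--Tate tower. Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[Sc]{Sc} Schoutens, H.: The use of ultraproducts in commutative algebra. Lecture Notes in Math. 1999, Springer, 2010.
\bibitem[Sk]{Sk} Skinner, C.: A note on the $p$-adic Galois representations attached to Hilbert modular forms. Doc. Math. 14 (2009).
\bibitem[SW1]{SW1} Skinner, C., Wiles, A.: Ordinary representations and modular forms. Proc. Nat. Acad. Sci. USA 94 (1997).
\bibitem[SW2]{SW2} Skinner, C., Wiles, A.: Residually reducible representations and modular forms. Publ. Math. IH\'ES 89 (1999).
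\bibitem[Sn]{Sn} Snowden, A.: Singularities of ordinary deformation rings. Math. Z. 288 (2018).
\bibitem[So]{So} Soul\'e, C.: $K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale. Invent. Math. 55 (1979).
\bibitem[Ta]{Ta} Taylor, R.: Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II. Publ. Math. IH\'ES 108 (2008).
\bibitem[Th]{Th} Thorne, J.: Automorphy lifting for residually reducible $l$-adic Galois representations. J. Amer. Math. Soc. 28 (2015).
\bibitem[WW1]{WW1} Wake, P., Wang-Erickson, C.: Ordinary pseudorepresentations and modular forms. Proc. Amer. Math. Soc. Ser. B 4 (2017).
\bibitem[WW2]{WW2} Wake, P., Wang-Erickson, C.: Deformation conditions for pseudorepresentations. Forum Math. Sigma 7 (2019).
\bibitem[WW3]{WW3} Wake, P., Wang-Erickson, C.: The Eisenstein ideal with squarefree level. Adv. Math. 380 (2021).
\bibitem[Wa]{Wa} Waldschmidt, M.: Transcendance et exponentielles en plusieurs variables. Invent. Math. 63 (1981).
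\end{thebibliography}
\end{document}
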